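\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\KK{\mathcal{K}}
\newcommand\WW{\mathcal{W}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\SSS{\mathcal{S}}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Stab{Stab}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Cubulated hyperbolic groups act smoothly on the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a word-hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. We prove that a finite index subgroup of $G$ acts faithfully on the closed interval by $C^\infty$ diffeomorphisms. By contrast, the right-angled Artin groups into which such groups embed almost never act faithfully with two derivatives, by a theorem of Kim and Koberda. The result applies to uniform arithmetic lattices of simplest type in $\mathrm{SO}(n,1)$ for every $n$, to hyperbolic Coxeter groups, to small cancellation groups, and to random groups at density below $1/6$. We deduce it from an algebraic statement: $G$ is virtually residually an iterated restricted wreath product of copies of $\Z$. In particular, $G$ is virtually residually Thompson's group $F$.
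\end{abstract}

\maketitle

\section{Introduction}

Let $I=[0,1]$. In this article we ask which groups embed in $\Diff_+^\infty(I)$. Kim and Koberda~\cite{KK} proved that $(F_2\times\Z)*\Z$ has no faithful $C^{1+\mathrm{bv}}$ action on a compact one--manifold. They deduced that a right-angled Artin group acts faithfully and smoothly only if it is a direct product of free products of free abelian groups.

Much of the interest in right-angled Artin groups comes from their subgroups. Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Every cubulated hyperbolic group virtually embeds in a right-angled Artin group~\cite{Agol,HW}, and so it virtually acts faithfully on $I$ by $C^1$ diffeomorphisms~\cite{FF,Jorquera}. The theorem of Kim and Koberda closes this route to higher regularity. We show that smooth actions nevertheless always exist.

\subsection{Statement of results}

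\begin{thm}\label{thm:main}
Every cubulated hyperbolic group has a finite index subgroup which embeds in $\Diff_+^\infty(I)$. The embedding can be chosen infinitely tangent to the identity at $\partial I$, and arbitrarily $C^\infty$--close to the trivial action on a finite generating set.
\end{thm}

None of the qualifications can be dropped. The finite index subgroup is needed because of torsion. Hyperbolicity is needed by~\cite{KK}. Infinite hyperbolic groups with property (T) are excluded by Thurston stability~\cite{Thurston}.

Theorem~\ref{thm:main} follows from an algebraic result. Let $\WW_0$ be the trivial group. Having defined $\WW_n$ as a group of permutations of $\Z^n$, let
\[\WW_{n+1}=\Big(\bigoplus_{\Z^n}\Z\Big)\rtimes\WW_n\]
act on $\Z^n\times\Z$ in the usual way. We say that a group is \emph{residually wreath} if each nontrivial element survives under a homomorphism to some $\WW_n$.

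\begin{thm}\label{thm:wreath}
Every cubulated hyperbolic group has a finite index subgroup which is residually wreath.
\end{thm}

It is essential that the wreath products are restricted. With direct products in place of direct sums, every right-angled Artin group would satisfy the conclusion.

\begin{cor}\label{cor:examples}
Each of the following groups has a finite index subgroup which embeds in $\Diff_+^\infty(I)$.
\begin{enumerate}
\item A uniform arithmetic lattice of simplest type in $\mathrm{SO}(n,1)$ for any $n\ge2$, or any uniform lattice in $\mathrm{SO}(3,1)$.
\item A hyperbolic Coxeter group.
\item A finitely presented $C'(1/6)$ group, or, with overwhelming probability, a random group at density less than $1/6$.
\item A hyperbolic free-by-cyclic group, or a one-relator group with torsion.
\end{enumerate}
\end{cor}

Thus $\Diff_+^\infty(I)$ contains hyperbolic groups of every cohomological dimension. Part (1) should be compared with lattices in higher rank simple Lie groups, whose $C^1$ actions on the circle have finite image~\cite{Ghys}.

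\begin{cor}\label{cor:manifolds}
Let $G$ be a cubulated hyperbolic group.
\begin{enumerate}
\item The group $G$ itself acts faithfully and smoothly on some compact one--manifold, possibly disconnected.
\item Some finite index subgroup of $G$ acts faithfully and smoothly on every manifold of positive dimension.
\item Every finitely generated group which is residually $G$ virtually embeds in $\Diff_+^\infty(I)$.
\end{enumerate}
\end{cor}

The right-angled Artin groups on the positive side of the Kim--Koberda classification are residually free, so they fall under part (3).

\begin{cor}\label{cor:F}
Every cubulated hyperbolic group has a finite index subgroup which is residually Thompson's group $F$.
\end{cor}

By contrast, a hyperbolic group of piecewise linear homeomorphisms of the circle is virtually free or virtually a surface group~\cite{DEKK}.

Our argument does not handle flats, and we do not know the answer to the following.

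\begin{que}
Suppose a virtually compact special group contains no copy of $(F_2\times\Z)*\Z$. Does it virtually embed in $\Diff_+^\infty(I)$?
\end{que}

\subsection{Notes and references}

Smooth faithful actions of surface groups on $I$ were constructed by Marquis and Souto~\cite{MS}, who also asked about certain fibered hyperbolic $3$--manifold groups. Some hyperbolic $3$--manifold groups act projectively on the circle~\cite{KKM}. Bonatti, Kim, Koberda and Triestino~\cite{BKKT} proved that small $C^1$ actions of a fibered $3$--manifold group are abelian when the monodromy has no eigenvalue of modulus one on first cohomology. Theorem~\ref{thm:main} shows that this rigidity does not survive passage to finite covers. The realization of $\WW_n$ by nested bumps is classical; see~\cite{Navas,Bleak}.

The proof runs as follows. Homomorphisms to $\WW_n$ come from towers of infinite cyclic covers, each defined by a finitely supported cocycle (Section~\ref{s:towers}). Compact hypersurfaces supply such cocycles, but each cover makes some other hypersurfaces noncompact. We must therefore open up a given loop without running out of compact hypersurfaces. In Section~\ref{s:colors} we pass to a finite cover in which short cycles of hyperplanes lift. In Section~\ref{s:unwind} we open the loop from the inside out, so that the damage done at each stage is confined to a set of bounded diameter. The essential content of the paper is Proposition~\ref{p:task}.

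Several ingredients have precedents. Making hyperplanes compact by iterated Dehn filling is due to Agol, Groves and Manning~\cite{Agol}. The shortening argument in Proposition~\ref{p:lift} is modeled on one of Groves and Manning~\cite[\S6]{GM}. Branched covers of cube complexes were used by Brady~\cite{Brady}. The outward order is in the spirit of the windmills of~\cite{DGO}, and it rests on Cannon's almost convexity~\cite{Cannon}.

\section{Background on cubulated hyperbolic groups}

\subsection{Cube complexes}
We use the combinatorial metric on the vertices of a CAT(0) cube complex. Half-spaces and carriers of hyperplanes are convex. If we delete the edges dual to a set of hyperplanes, then each remaining component is the $1$--skeleton of a convex subcomplex. Two crossing hyperplanes which both meet a convex subcomplex cross inside it.

A cubulated hyperbolic group is virtually compact special~\cite{Agol}. Hence it is residually finite and its quasiconvex subgroups are separable~\cite{HW}.

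\subsection{Hyperbolic graphs}
A graph is \emph{$\delta$--hyperbolic} if its geodesic triangles are $\delta$--slim, where $\delta$ is a positive integer. Every loop in such a graph is a product of conjugates of loops of length at most $16\delta$~\cite[III.H.2]{BH}. We need two further facts.

\begin{thm}[{\cite[\S2]{KR}}]\label{t:KR}
For all $\delta,c$ there is $\delta_1$ with the following property. Let $f\colon A\to B$ be a map of connected graphs which is bijective on vertices and takes edges to edges. Suppose $A$ is $\delta$--hyperbolic, and that $f([x,y])$ has diameter at most $c$ for every geodesic $[x,y]$ such that $f(x),f(y)$ are adjacent. Then $B$ is $\delta_1$--hyperbolic.
\end{thm}

\begin{thm}[Cartan--Hadamard; {\cite[6.8.M]{Gromov}, \cite[Theorem A.1]{Coulon}}]\label{t:CH}
For each $\delta_1$ there are $\delta_2,r_0$ with the following property. Suppose that in a connected graph every loop is a product of conjugates of loops of length at most $16\delta_1$, and every geodesic triangle of perimeter at most $r_0$ is $\delta_1$--slim. Then the graph is $\delta_2$--hyperbolic.
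\end{thm}

\subsection{Dehn filling}
Let $\QQ$ be a finite collection of quasiconvex subgroups of a hyperbolic group $G$. Its \emph{height} is the largest number of distinct cosets $xQ$, with $Q\in\QQ$, for which the groups $xQx^{-1}$ have infinite common intersection. The height is finite, and it is zero exactly when all members of $\QQ$ are finite. If it is positive, then $\QQ$ induces a relatively hyperbolic structure on $G$. The associated \emph{cusped space} is a hyperbolic graph obtained by attaching horoballs to a Cayley graph of $G$.

\begin{thm}\label{t:fill}
Suppose $G$ is cubulated and $\QQ$ has positive height. There is $R$ such that for every $C$ there is a normal subgroup $K\le G$ with the following properties.
\begin{enumerate}
\item The group $G/K$ is cubulated and hyperbolic. The images of the members of $\QQ$ form a collection of quasiconvex subgroups of smaller height.
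\item If a geodesic of the cusped space with endpoints in a coset $xQ$ reaches depth $R$ in a horoball $A$, then $K\cap\Stab A\le xQx^{-1}$.
\item If $1\ne g\in K$, then a geodesic from $1$ to $g$ reaches depth $C$ in a horoball $A$ such that $d(1,fg)<d(1,g)$ for some $f\in K\cap\Stab A$.
\end{enumerate}
\end{thm}

Here $K$ is the kernel of a sufficiently long $\QQ$--filling along finite index subgroups. Part (1) combines height reduction (\cite[Appendix]{Agol}, \cite[\S6]{GM}) with the Malnormal Special Quotient Theorem~\cite{Wise,AGM}. Part (2) follows from~\cite[Lemma 6.8]{GM} and the definition of a $\QQ$--filling. Part (3) is the Greendlinger Lemma~\cite[Theorem 6.7]{GM}.

In the next statement, consecutive vertices of a path may be equal.

\begin{prop}\label{p:lift}
Let a cubulated hyperbolic group $G$ act on a connected graph $\KK$ with finitely many orbits of vertices and edges, and with quasiconvex vertex stabilizers. For each $r$ there is a finite index subgroup $G'$ with the following property. For every path $a_0,\dots,a_n$ with $n\le r$ and $a_n\in G'a_0$, there is a closed path $b_0,\dots,b_n$ with $b_i\in G'a_i$ for all $i$.
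\end{prop}

\begin{proof}
Let $\QQ$ consist of the stabilizers of a set of orbit representatives. We induct on its height. If the height is zero, then $\KK$ is locally finite. By residual finiteness we can choose $G'$ so that no nontrivial element moves a vertex by at most $r$. The given path is then closed.

Suppose the height is positive. To a vertex $xo$, where $o$ is a representative, associate the coset $x\Stab o$. Cosets of adjacent vertices lie within some distance $c$ of each other. Let the cusped space be $\delta$--hyperbolic, and take $K$ from Theorem~\ref{t:fill} with $C>R+c+2r\delta$.

We first show that $K$ has the stated lifting property. Let $a_0,\dots,a_n=ga_0$ be a path with $g\in K$. After translating, $a_0$ is a representative. Among all such paths from $a_0$ through the same sequence of $K$--orbits, choose the path and $g$ so that $d(1,g)$ is minimal. Suppose $g\ne1$, and take $A$ and $f$ from part (3). The points $1$ and $g$ are joined by a broken geodesic with at most $2r+1$ pieces. Each piece has length at most $c$, or has both ends in the coset of some $a_i$. By the choice of $C$, a piece of the second kind reaches depth $R$ in $A$. By part (2), $f$ fixes the corresponding $a_i$. The path $a_0,\dots,a_i,fa_{i+1},\dots,fa_n=fga_0$ now contradicts minimality. So $g=1$.

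By part (1), induction applies to the action of $G/K$ on $K\backslash\KK$. Let $G'$ be the preimage of the resulting subgroup. Given a path in $\KK$, project it to $K\backslash\KK$, replace it by a closed path, lift this to $\KK$, and apply the previous paragraph.
\end{proof}

\section{The smoothability of towers}\label{s:towers}

\subsection{Wreath products}

\begin{lem}\label{l:smooth}
A finitely generated residually wreath group admits an embedding as in Theorem~\ref{thm:main}, and it is residually $F$.
\end{lem}

\begin{proof}
Put $J_0=(0,1)$. Inductively choose a nontrivial diffeomorphism $\tau_i$ compactly supported in $J_{i-1}$, and an open interval $J_i\subset J_{i-1}$ whose $\tau_i$--translates are disjoint. By induction, $\langle\tau_1,\dots,\tau_n\rangle\cong\WW_n$, the translates of $J_n$ are disjoint and are permuted as $\Z^n$ is, and the stabilizer of $J_n$ fixes it pointwise. The $\tau_i$ can be chosen arbitrarily $C^\infty$--close to the identity. They can also be chosen in $F$, which gives the last assertion.

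Enumerate the nontrivial elements $g_1,g_2,\dots$ of the group. Choose disjoint closed intervals $I_j\subset(0,1)$ accumulating only at $0$. On $I_j$, let the group act through some $\WW_n$ in which $g_j$ survives. The generators act as fixed words in the $\tau_i$, so we can make them $\eta_j$--close to the identity in the $C^j$ norm, for any prescribed $\eta_j>0$. If $\eta_j\to0$ fast enough, then the union of these actions is smooth, faithful, flat at $\partial I$, and as small as we wish.
\end{proof}

\subsection{Towers of cyclic covers}
Fix a finite connected square complex $Y_0$. Given a connected cover $Y\to Y_0$ and a cocycle $c\in Z^1(Y;\Z)$, write $Y[c]$ for a component of the associated $\Z$--cover of $Y$. A \emph{tower cover} is a cover obtained from $Y_0$ by finitely many such steps, each using a \emph{finitely supported} cocycle.

\begin{lem}\label{l:tower}
If a loop in $Y_0$ has a non-closed lift to a tower cover, then its class survives under a homomorphism $\pi_1Y_0\to\WW_n$.
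\end{lem}

\begin{proof}
We show by induction that the fiber of a tower cover $Y$ with $n$ steps is an orbit of an action of $\pi_1Y_0$ on $\Z^n$ through $\WW_n$. Let $c$ be a finitely supported cocycle on $Y$. For $\omega$ in the fiber, let $\beta(g,\omega)$ be the sum of $c$ along the lift of $g$ from $\omega$ to $g\omega$. For all other $\omega\in\Z^n$, put $\beta(g,\omega)=0$. A fixed loop has only finitely many lifts meeting the support of $c$, so $\beta(g,\cdot)$ is finitely supported. Hence $g(\omega,t)=(g\omega,t+\beta(g,\omega))$ defines an action through $\WW_{n+1}$, and the fiber of $Y[c]$ is one of its orbits.
\end{proof}

Call a connected cover of $Y_0$ \emph{admissible} if each of its finite connected subcomplexes embeds, over $Y_0$, in a tower cover.

\begin{lem}\label{l:limit}
If $Y$ is admissible and $c$ is a pointwise limit of finitely supported cocycles on $Y$, then $Y[c]$ is admissible.
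\end{lem}

\begin{proof}
Let $T\subset Y[c]$ be finite and connected. Choose a finitely supported cocycle $c'$ which agrees with $c$ on the image of $T$. Let $T'\subset Y$ be a finite connected subcomplex containing this image, the support of $c'$, and every square meeting that support. Embed $T'$ in a tower cover $Y'$, and extend $c'|_{T'}$ by zero. Every square of $Y'$ containing an edge of the support lies in $T'$, so the extension $c''$ is a cocycle. Then $T$ embeds in a tower cover $Y'[c'']$.
\end{proof}

\section{A finite graph of colors}\label{s:colors}

Let a hyperbolic group $G$ act properly and cocompactly on a CAT(0) cube complex $X$. Passing to a finite index subgroup, we assume that the action is free with special quotient. Call the $k$ orbits of hyperplanes \emph{types}. Hyperplanes of the same type do not cross. For a type $u$, a \emph{$u$--region} is a component of the $1$--skeleton after the edges dual to hyperplanes of type $u$ are deleted. A hyperplane of type $u$ borders two $u$--regions.

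\subsection{The graph of members}
A \emph{member} is a vertex, a hyperplane, or a region of $X$. We regard a member as a convex set of vertices, using the carrier in the case of a hyperplane. Members of different kinds or types count as distinct. The family of members is locally finite and $G$--invariant, so the stabilizer of a member acts cocompactly on it and is quasiconvex.

Choose an integer $\delta\ge1$ such that geodesic triangles and quadrilaterals in $X$ are $\delta$--slim. Let $h$ bound the number of members within $\delta$ of a vertex. Let $\KK$ be the graph on the set of members in which distinct members are adjacent if their distance in $X$ is at most $2\delta$. It has finitely many orbits of vertices and edges.

There is $\delta_1$ such that every full subgraph of $\KK$ containing all vertices of $X$ is $\delta_1$--hyperbolic. To see this, attach to $X^{(1)}$ a pendant edge for each other member of the subgraph, at one of the vertices of that member. If two members are adjacent, then by convexity a geodesic between their attaching points stays within $3\delta$ of their union. So Theorem~\ref{t:KR} applies.

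Take $\delta_2$ and $r_0$ from Theorem~\ref{t:CH}, and put
\[\kappa=4\delta_2+14,\qquad \rho=h(\kappa+4)+5.\]

\subsection{Windows}
A member \emph{follows} a geodesic segment $s$ if it is within $\delta$ of every vertex of $s$.

\begin{lem}\label{l:window}
There is $L\ge\delta$ such that every geodesic segment of length $L$ contains a subsegment $s$, divided by $4h+1$ marked edges into $4h+2$ \emph{gaps}, with the following properties.
\begin{enumerate}
\item No vertex follows $s$. For some type $u$, no hyperplane of type $u$ and no $u$--region follows $s$.
\item Suppose a geodesic $[p,p']$ contains a gap of $s$. Then every path of length at most $\kappa+4$ from $p$ to $p'$ in $\KK$ contains a member which follows $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=\kappa+4$, $R=(2n+3)\delta$ and $m_0=2R+2\delta+3$. Put
\[\Lambda=(4h+2)(2n+3)+k(2\delta+2),\qquad L=\Lambda^{h+1}m_0.\]
Start with the whole segment. If some member follows a subsegment whose length is $1/\Lambda$ of the current length, but does not follow the current segment, then pass to that subsegment. Each passage increases the number of members following the segment, so there are at most $h$ passages. We arrive at a segment $s$ of length $\Lambda m$, with $m\ge m_0$, such that any member following a subsegment of length $m$ follows $s$. Mark edges so that each gap has length at least $2m(n+1)$.

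(1) The first assertion holds since $|s|>2\delta$. For some $u$, at least $2\delta+2$ hyperplanes of type $u$ cross $s$. Let $a$ be a $u$--region or a hyperplane of type $u$. Each of these hyperplanes, other than $a$ itself, separates $a$ from an endpoint of $s$. So $a$ is not within $\delta$ of both endpoints.

(2) A path $a_0,\dots,a_{n'}$ with $n'\le n$ gives a broken geodesic from $p$ to $p'$ with at most $2n+1$ pieces. Each piece lies in some $a_i$ or has length at most $2\delta$. So the gap lies in the $R$--neighborhood of $\bigcup a_i$. The gap has more than $2m(n+1)$ vertices, so two of them at distance at least $2m$ are within $R$ of the same $a_i$. By slimness of quadrilaterals and convexity, $a_i$ follows a subsegment of length $m$. Hence it follows $s$.
\end{proof}

\subsection{Choosing the finite index subgroup}
Put $r=2r_0+16\delta_1+20\rho+3L$. For each member $a$, the set $\{g: d(a,ga)\le 4L\}$ is a finite union of double cosets of $\Stab a$. By separability there is a finite index normal subgroup $G_1$ in whose orbits distinct members are more than $4L$ apart. Apply Proposition~\ref{p:lift} to the action of $G_1$ on $\KK$, obtaining $G_2\le G_1$.

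The \emph{color} of a member is its $G_2$--orbit. The color of an edge of $X$ is the color of its dual hyperplane. Let $V$ be the finite set of colors, and let $\Gamma$ be the simplicial graph on $V$ in which two colors are adjacent if they have adjacent representatives. We have arranged that:
\begin{enumerate}
\item[(C1)] distinct members at distance at most $4L$ in $X$ have distinct colors;
\item[(C2)] every closed path of length at most $r$ in $\Gamma$ lifts to a closed path in $\KK$.
\end{enumerate}

Let $\sigma\subset V$ contain no color of a vertex of $X$. Write $\Gamma_\sigma$ for the full subgraph on $V\setminus\sigma$, which is connected. Write $d_\sigma$ for its metric and $B_\sigma(a,t)$ for its balls. Let $\widehat\Gamma_\sigma$ be the cover of $\Gamma_\sigma$ associated with the normal closure of the loops of length at most $r$. Enumerate its vertices in order of nondecreasing distance from a base vertex $o$.

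\begin{lem}\label{l:cover}
The following hold in $\widehat\Gamma_\sigma$.
\begin{enumerate}
\item If two vertices are at distance at most $r/2$, then their images in $\Gamma_\sigma$ are at the same distance.
\item Any two predecessors of a vertex $z$ which lie within distance $5$ of $z$ are joined by a path of length at most $\kappa$ consisting of predecessors of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A geodesic upstairs and a geodesic downstairs form a loop of length at most $r$ in $\Gamma_\sigma$, and this loop lifts to a closed path.

(2) We first show that $\widehat\Gamma_\sigma$ is $\delta_2$--hyperbolic. Let $\KK_\sigma\subset\KK$ be the preimage of $\Gamma_\sigma$, which is $\delta_1$--hyperbolic. By (C2), each loop of length at most $r$ in $\Gamma_\sigma$ is a product of conjugates of loops of length at most $16\delta_1$. So the same is true of every loop in $\widehat\Gamma_\sigma$.

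Take a geodesic triangle of perimeter at most $r_0$ in $\widehat\Gamma_\sigma$, project it to $\Gamma_\sigma$, and lift it to a closed path in $\KK_\sigma$. A path of length at most $r/2$ between two points of the lifted triangle forms, with an arc of the triangle, a loop of length at most $r$. It therefore transfers to a path between the corresponding points in $\widehat\Gamma_\sigma$. Hence the lifted sides are geodesics, and the original triangle is $\delta_1$--slim. Theorem~\ref{t:CH} now applies.

Let $n=d(o,z)$. Move each of the two predecessors $\delta_2+1$ steps along a geodesic towards $o$, stopping if $o$ is reached, and join the resulting points by a geodesic. Either both points equal $o$, or both are within $n-\delta_2-1$ of $o$, in which case the joining geodesic stays within $n-1$ of $o$. The whole path has length at most $4(\delta_2+1)+10=\kappa$.
\end{proof}

\subsection{The word of a group element}\label{ss:word}
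Let $Y_0\subset[0,1]^V$ consist of all edges of the cube, together with the squares spanned by pairs of adjacent colors. Its fundamental group is the commutator subgroup of the right-angled Coxeter group on $\Gamma$.

Fix a vertex $x_0\in X$. Send a vertex $x$ to the vector which records, modulo $2$, the number of hyperplanes of each color separating $x$ from $x_0$. Crossing hyperplanes have adjacent colors, so this defines a color-preserving map $X^{(2)}\to Y_0$. It is invariant under a finite index subgroup $G_0\le G_2$, and so it induces a homomorphism
\[\iota\colon G_0\to\pi_1Y_0.\]

Fix $1\ne g\in G_0$ and a geodesic $\gamma$ from $x_0$ to $gx_0$. By (C1), $\gamma$ is longer than $4L$. Cut it into $m\ge1$ blocks of length $L$, followed by a shorter remainder. Lemma~\ref{l:window} gives a \emph{window} $s_i$ in the $i$th block. For a window $s$, let $\sigma(s)$ be the set of colors of the members following $s$. In $s_i$, unmark every edge whose color lies in $\sigma(s_{i-1})\cup\sigma(s_i)\cup\sigma(s_{i+1})$.

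\begin{lem}\label{l:W}
The following hold for each window $s=s_i$.
\begin{enumerate}
\item[(W1)] The set $\sigma(s)$ has at most $h$ elements, and they are pairwise adjacent. Each is equal or adjacent to the color of every edge of $s$, and to the color of every region containing a vertex of $s$. None is the color of a vertex.
\item[(W2)] For some type $u$, the set $\sigma(s)$ contains no color of a $u$--region or of a hyperplane of type $u$.
\item[(W3)] The window $s$ has at least $h+1$ marked edges. If $e$ is a marked edge of $s$, and $e'\ne e$ is a marked edge of $s_{i-1}$, $s_i$ or $s_{i+1}$, then their colors $y,y'$ lie outside $\sigma(s)$ and $d_{\sigma(s)}(y,y')>\kappa+2$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (W1) and (W2) follow from the definitions and Lemma~\ref{l:window}(1). By (C1), edges of $\gamma$ at distance at most $4L$ have distinct colors, so at most $3h$ edges of $s$ were unmarked.

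Let $[p,p']$ be the part of $\gamma$ between $e$ and $e'$. It contains a gap of $s$. Suppose $d_{\sigma(s)}(y,y')\le\kappa+2$. A path realizing this distance, together with the colors of the vertices of $[p,p']$, forms a closed path in $\Gamma$ of length at most $2L+\kappa+4\le r$. Lift it to $\KK$ by (C2), and translate the lift so that it passes through $p$. By (C1), it then passes through all the vertices of $[p,p']$. The rest of the lift is a path of length at most $\kappa+4$ from $p$ to $p'$, no member of which follows $s$. This contradicts Lemma~\ref{l:window}(2).
\end{proof}

\section{Unwinding a path}\label{s:unwind}

The aim of this section is the following result.

\begin{thm}\label{t:unwind}
The loop $\iota(g)$ has a non-closed lift to an admissible cover of $Y_0$.
\end{thm}

\subsection{Models and surgery}
A \emph{model} is a based CAT(0) cube complex $\Sigma$ with a cubical map $\epsilon\colon\Sigma\to[0,1]^V$ taking the base vertex to $0$, such that the edges of $\Sigma$ and the squares spanned by adjacent colors form an admissible cover $Y(\Sigma)$ of $Y_0$. In particular, each vertex has exactly one edge of each color. The cube $[0,1]^V$ is a model.

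For a color $y$, a \emph{$y$--sheet} is a component of the subgraph of edges whose colors are equal or adjacent to $y$. The $y$--edges of a $y$--sheet are all dual to one hyperplane, and we say that the sheet belongs to this hyperplane. A hyperplane is \emph{clean} if all the sheets belonging to it are finite.

\begin{lem}[Surgery]\label{l:surgery}
Let $H,H'$ be crossing hyperplanes of a model $\Sigma$, with non-adjacent colors $y,y'$. If $H$ is clean, then there are a model $\Sigma'$ and a based, color-preserving cubical map $\Sigma'\to\Sigma$ such that:
\begin{enumerate}
\item no hyperplane over $H$ crosses a hyperplane over $H'$;
\item a hyperplane over a clean hyperplane $A$ is clean, unless $A$ crosses $H$ and the color of $A$ is adjacent to both $y$ and $y'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma^-$ be the union of the cubes which do not meet both $H$ and $H'$. It contains $Y(\Sigma)$. Each vertex link of $\Sigma^-$ is obtained from a flag complex by deleting the open star of at most one edge, so it is flag. Thus the universal cover $\Sigma'$ of $\Sigma^-$ is CAT(0), and (1) holds.

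The complex $\Sigma^-$ is the union of the four convex subcomplexes spanned by the half-spaces $H^\pm$ and $H'^\pm$. The nerve of this covering is a $4$--cycle, so $\pi_1\Sigma^-\cong\Z$. Let $c$ be the cochain equal to $1$ on the edges which pass from $H^-$ to $H^+$ inside $H'^+$, and to $0$ on all other edges. It is a cocycle on $\Sigma^-$ and takes the value $\pm1$ on the boundary of a deleted square. Hence $Y(\Sigma')=Y(\Sigma)[c]$.

A $y$--sheet has no edge of color $y'$, so it lies on one side of $H'$. Thus $c$ is the sum of its restrictions to the sheets of $H$ lying in $H'^+$. Each restriction is a cocycle on $Y(\Sigma)$, and it is finitely supported because $H$ is clean. By Lemma~\ref{l:limit}, $\Sigma'$ is a model.

For (2), let $S$ be a sheet of $A$, and let $a$ be the color of $A$. If $S$ has no edge dual to $H$, or none dual to $H'$, then it lies in one of the four half-spaces and lifts homeomorphically. Otherwise $y$ and $y'$ are both equal or adjacent to $a$. Since they are distinct and non-adjacent, both are adjacent to $a$. An edge of $S$ dual to $H$ then spans a square with an $a$--edge of $S$, so $A$ crosses $H$.
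\end{proof}

The colors of $\gamma$ spell an edge path from the base vertex of any model. We call it \emph{the path}, and we regard the windows as subpaths of it. Its convex hull is a finite complex, whose hyperplanes are exactly those crossed by the path. A surgery maps the new hull into the old one.

\emph{From now on we consider only hyperplanes crossed by the path.} We write $N(A)$ for the $1$--skeleton of the carrier of $A$ in the hull.

A hyperplane of color $a\notin\sigma$ is \emph{$\sigma$--thin} if every hyperplane crossing it has color in $\sigma\cup B_\sigma(a,2)$. A window $s$ is \emph{resolved} if one of its marked edges is dual to a $\sigma(s)$--thin hyperplane. Hyperplanes which cross have images which cross, so both properties persist under surgery.

\begin{lem}\label{l:chain}
If every window is resolved, then the path is not closed.
\end{lem}

\begin{proof}
Let $e_i$ be a marked edge of $s_i$ dual to a $\sigma(s_i)$--thin hyperplane $H_i$. Let $H_i^+$ be the half-space that the path enters at $e_i$. By (W3), $H_i$ and $H_{i+1}$ are distinct and do not cross. By (C1), the path does not cross $H_i$ at any other edge within $4L$ of $e_i$. So $H_{i+1}$ lies in $H_i^+$ and $H_i$ lies in $H_{i+1}^-$, whence $H_{i+1}^+\subset H_i^+$. The path starts in $H_1^-$ and ends in $H_m^+\subset H_1^+$.
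\end{proof}

\subsection{The induction}
For $E\subset V$, let $E^+$ be the set of colors equal or adjacent to a color of $E$. For $\sigma\subset V$, let $K(\sigma)$ be the union of the balls $B_\sigma(a,1)$ over all colors $a\notin\sigma$ adjacent to every color of $\sigma$.

\begin{defn}
A \emph{task} in a model consists of sets of colors $\sigma,D,C$, a nonempty set $\SSS$ of windows, and a subgraph $U$ of the hull. We require that $\sigma\subset\sigma(s)$ for all $s\in\SSS$. We require that $U$ contain the windows of $\SSS$, and that it be a union of components of the graph formed by the vertices of the hull and its edges with colors in $C$.

A hyperplane \emph{meets} $U$ if it is dual to an edge of $U$. It is \emph{usable} if it meets $U$ and its color is not in $D\cup\sigma$. We further require the following.
\begin{enumerate}
\item[(T1)] We have $D=E_1^+\cup\dots\cup E_{|\sigma|}^+$ where, for every $s\in\SSS$, each $E_i$ is disjoint from $\sigma(s)$ and has $d_{\sigma(s)}$--diameter at most $\kappa$.
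\item[(T2)] Usable hyperplanes are clean.
\item[(T3)] If $A$ meets $U$ and its color lies in $K(\sigma)$, then $N(A)\subset U$.
\end{enumerate}
\end{defn}

One should think of $\sigma$ as the colors that we are now allowed to spoil, and of $D$ as the colors that may have been spoiled earlier. After a surgery we replace $U$ by its preimage in the new hull. This preserves every requirement except possibly (T2).

\begin{prop}\label{p:task}
Given a task, there is a finite sequence of surgeries after which every window of $\SSS$ is resolved, and for which the following holds.
\begin{enumerate}
\item[$(*)$] Let $A$ be a clean hyperplane of the initial model, of color $a$. Every hyperplane over $A$ in the final model is clean, unless $a\in\sigma(s)$ for some $s\in\SSS$ and $A$ crosses a usable hyperplane whose color is adjacent to $a$.
\end{enumerate}
\end{prop}

\begin{proof}
We use downward induction on $|\sigma|$, which is at most $h$.

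\smallskip
\emph{Step 1: Thinning.}
Suppose a usable hyperplane $H$ is not $\sigma$--thin. Then it crosses a hyperplane $H'$ such that their colors lie outside $\sigma$ and are at $d_\sigma$--distance at least $3$. Perform surgery on $H,H'$. Every common neighbor of the two colors lies in $\sigma$. So (T2) is preserved, and the surgery is consistent with $(*)$.

Each such surgery permanently uncrosses the hyperplanes dual to some pair of edges of the path. After finitely many surgeries we therefore reach a model $\Sigma$ in which every usable hyperplane is clean and $\sigma$--thin.

Let $s\in\SSS$ satisfy $\sigma(s)=\sigma$. By (W3) and (T1), each $E_i^+$ contains the color of at most one marked edge of $s$. There are at least $h+1$ marked edges, so one of them is dual to a usable hyperplane. Thus $s$ is resolved. Let $\SSS'$ be the set of $s\in\SSS$ with $\sigma(s)\ne\sigma$. If $\SSS'$ is empty, as it is when $|\sigma|=h$, then we are done.

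\smallskip
\emph{Step 2: Locating $U$ in $\widehat\Gamma_\sigma$.}
This step and the next take place in $\Sigma$. Fix $s\in\SSS$ and a type $u$ as in (W2). Consider the finite graph whose vertices are the colors of $u$--regions and whose edges are the colors of hyperplanes of type $u$. None of these colors lies in $\sigma(s)$, and each edge is adjacent in $\Gamma$ to its endpoints.

Contract the edges lying in $D$, and call the resulting classes of vertices \emph{clusters}. By (T1), the endpoints of the edges in a single $E_i^+$ form a set of $d_\sigma$--diameter at most $\kappa+4$. Hence each cluster has $d_\sigma$--diameter at most $h(\kappa+4)$.

For an edge $y$ of this graph, let $\partial y$ be the sum of the clusters of its endpoints, taken in the $\F_2$--vector space spanned by the clusters. Let $R_0$ be the cluster of the $u$--region containing $x_0$. For a vertex $q$ of $\Sigma$, put
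\[\Phi(q)=R_0+\sum_y\epsilon_y(q)\,\partial y.\]
This is a sum of an odd number of distinct clusters, and in particular it is not zero. Choose a color $\ell(q)$ in one of these clusters, depending only on $\Phi(q)$. If $q_0$ is a vertex of the path, then the sum telescopes. In that case $\Phi(q_0)$ is the single cluster of the $u$--region containing the corresponding vertex of $\gamma$. We obtain the following.

\begin{enumerate}
\item[$(\dagger)$] Let $a\notin\sigma$ be equal or adjacent to the color of the $u$--region at a vertex $q_0$ of the path. Suppose $\epsilon(q)$ and $\epsilon(q_0)$ differ only in coordinates lying in $D\cup\sigma\cup B_\sigma(a,4)$. Then $d_\sigma(\ell(q),a)\le\rho$.
\end{enumerate}
Indeed, every cluster occurring in $\Phi(q)$ then meets $B_\sigma(a,5)$.

Let $A$ be a usable hyperplane of color $a$, and let $q_0$ be an endpoint of an edge of the path dual to $A$. A hyperplane separating $q_0$ from a vertex of $N(A)$ equals $A$ or crosses it. Since $A$ is $\sigma$--thin, $(\dagger)$ gives
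\begin{equation}\label{e:carrier}
d_\sigma(\ell(q),a)\le\rho\quad\text{for all vertices }q\in N(A).
\end{equation}

The function $\Phi$ changes along an edge of $U$ only if the dual hyperplane is usable. So $\ell$ changes by at most $2\rho$ along every edge of $U$. Each component of $U$ is the $1$--skeleton of a simply connected cube complex, and the boundary of a square gives a loop of length at most $8\rho\le r$ in $\Gamma_\sigma$. Therefore $\ell$ lifts to a map $\lambda$ from the vertices of $U$ to $\widehat\Gamma_\sigma$ which changes by at most $2\rho$ along edges.

Suppose $T\subset U$ is connected and $\ell(T)\subset B_\sigma(a,\rho)$. By Lemma~\ref{l:cover}(1), there is a unique lift of $a$ within distance $\rho$ of all of $\lambda(T)$. We denote it by $\lambda(T,a)$.

\smallskip
\emph{Step 3: Subtasks.}
Let $s\in\SSS'$ and $v\in\sigma(s)\setminus\sigma$. By (W1) and $(\dagger)$, the vertex $\lambda(s,v)$ is defined. Let $z(s)$ be the first of these vertices, as $v$ varies, in the enumeration of $\widehat\Gamma_\sigma$. List the distinct values of $z(s)$ in increasing order as $z_1,\dots,z_p$. Let $v_j$ be the color of $z_j$, and let $F_j$ be the set of colors of the predecessors of $z_j$ within distance $5$ of $z_j$. Put
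\begin{align*}
\SSS_j&=\{s\in\SSS': z(s)=z_j\},&\sigma_j&=\sigma\cup\{v_j\},\\
D_j&=D\cup F_j^+,&C_j&=C\cap\big(D\cup\sigma\cup B_\sigma(v_j,4)\big).
\end{align*}
By (W1), the edges of the windows of $\SSS_j$ have colors in $C_j$. Let $U_j$ be the union of those components of the $C_j$--colored subgraph of $U$ which contain such a window. Applying $(\dagger)$ to each component gives
\begin{equation}\label{e:Uj}
d(\lambda(q),z_j)\le\rho\quad\text{for all vertices }q\in U_j.
\end{equation}

We check (T1) for these data. Let $s\in\SSS_j$ and $v\in\sigma(s)\setminus\sigma$. The vertex $\lambda(s,v)$ is within $2\rho$ of $z_j$. By Lemma~\ref{l:cover}(1), it is the only lift of $v$ within $\kappa+5$ of $z_j$. It is not a predecessor of $z_j$. So the paths given by Lemma~\ref{l:cover}(2) project into $\Gamma_{\sigma(s)}$. Hence $F_j$ is disjoint from $\sigma(s)$ and has $d_{\sigma(s)}$--diameter at most $\kappa$.

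We check (T3). Let $A$ meet $U_j$ and have color $a\in K(\sigma_j)$. Then $a\in K(\sigma)\cap B_\sigma(v_j,2)$, so $N(A)\subset U$. Let $b$ be the color of a hyperplane crossing $A$. That hyperplane meets $U$, so $b\in C$. If $b\notin D\cup\sigma$, then the hyperplane is usable and hence $\sigma$--thin, so $d_\sigma(b,a)\le2$. In either case $b\in C_j$. Thus all edges of $N(A)$ have colors in $C_j$, and $N(A)\subset U_j$.

\smallskip
\emph{Step 4: Performing the subtasks in order.}
We apply the inductive hypothesis to the data $(\sigma_j,D_j,C_j,\SSS_j,U_j)$ for $j=1,\dots,p$ in turn. It remains to check that (T2) holds for the $j$th subtask after the first $j-1$ have been performed.

Take a hyperplane which is usable for the $j$th subtask at that time. Let $A$ be its image in $\Sigma$, and let $a$ be its color. Then $A$ meets $U_j$ and $a\notin D_j\cup\sigma_j$. In particular $A$ is usable in $\Sigma$, hence clean, and $d_\sigma(a,v_j)\le4$.

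Suppose our hyperplane is not clean. Then its image ceased to be clean during the $i$th subtask, for some $i<j$. Apply $(*)$ to that subtask and project to $\Sigma$. We find that $a\in\sigma(s)$ for some $s\in\SSS_i$. We also find that $A$ crosses a hyperplane $H$ which meets $U_i$, and whose color $y\notin D\cup\sigma$ is adjacent to $a$.

By (W1), $a$ is adjacent to every color of $\sigma$, and $d_\sigma(a,v_i)\le1$. Thus $a,y\in K(\sigma)$, and (T3) gives $N(A)\cup N(H)\subset U$. By \eqref{e:carrier}, the vertices $\hat a=\lambda(N(A),a)$ and $\lambda(N(H),y)$ are defined. Consecutive terms of the sequence
\[U_j,\quad N(A),\quad N(H),\quad U_i\]
intersect. By \eqref{e:Uj}, it follows that $\hat a$ is within $2\rho$ of $z_j$ and within $4\rho$ of $z_i$. Lemma~\ref{l:cover}(1) now gives
\[d(\hat a,z_j)=d_\sigma(a,v_j)\le4,\qquad d(\hat a,z_i)=d_\sigma(a,v_i)\le1.\]
So $z_i$ is a predecessor of $z_j$ within distance $5$. Hence $v_i\in F_j$ and $a\in F_j^+\subset D_j$, which is a contradiction. This proves (T2).

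All the subtasks can therefore be performed, and every window of $\SSS$ is then resolved. A hyperplane which is usable for a subtask lies over one which is usable for the original task. So $(*)$ follows from Step 1 and from $(*)$ for the subtasks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unwind}]
Start with the model $[0,1]^V$, in which every hyperplane is clean. Take $\sigma=D=\varnothing$ and $C=V$. Let $\SSS$ be the set of all windows, and let $U$ be the $1$--skeleton of the hull. This is a task. By Proposition~\ref{p:task} and Lemma~\ref{l:chain}, there is a model $\Sigma$ in which the path is not closed. The path is a lift of $\iota(g)$ to the admissible cover $Y(\Sigma)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:wreath}]
The subgroup $G_0$ and the homomorphism $\iota$ of Section~\ref{ss:word} were chosen before $g$. Let $1\ne g\in G_0$. By Theorem~\ref{t:unwind}, the loop $\iota(g)$ has a non-closed lift to an admissible cover. This lift lies in a finite connected subcomplex, which embeds in a tower cover. By Lemma~\ref{l:tower}, $\iota(g)$ survives in some $\WW_n$. So $G_0$ is residually wreath, which is Theorem~\ref{thm:wreath}. Theorem~\ref{thm:main} follows from Lemma~\ref{l:smooth}.
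\end{proof}

Corollary~\ref{cor:F} also follows from Lemma~\ref{l:smooth}.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Each of these groups is hyperbolic and virtually cubulated. See~\cite{BHW,KM,BW} for (1), \cite{NR} for (2), \cite{Wise04,OW} for (3), and~\cite{HagenWise,Wise} for (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
Let $G_0\le G$ be a residually wreath subgroup of finite index, acting on $I$ as in Theorem~\ref{thm:main}.

(1) The induced action of $G$ on $G\times_{G_0}I$ is smooth and faithful.

(2) A manifold of dimension $d\ge1$ contains a copy of $I\times S^{d-1}$ in its interior. Let $G_0$ act on the first factor. The action is infinitely tangent to the identity along the boundary, so it extends smoothly by the identity.

(3) Let $\Pi$ be finitely generated and residually $G$. It has finitely many subgroups of index at most $[G:G_0]$. So the intersection of the subgroups $f^{-1}(G_0)$, over all homomorphisms $f\colon\Pi\to G$, has finite index in $\Pi$. This intersection is residually $G_0$, hence residually wreath, and Lemma~\ref{l:smooth} applies.
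\end{proof}

\end{document}
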